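# Heat decay on forms on nilpotent Lie groups: general pinching and irrational exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rumin pinched the Novikov–Shubin exponents of a graded nilpotent Lie group between gaps in the weights of its cohomology, in degrees where the cohomology has pure weight. We remove both the grading and the purity hypothesis. We then show that, on 1-forms of two-step groups, every real number in the pinching interval is attained. We also construct a closed nilmanifold with an irrational Novikov–Shubin invariant.

## 1. Known results and new results

Let $G$ be a simply connected nilpotent Lie group of dimension $n$ with a left-invariant metric. For $0\le k<n$, let $F_k(\lambda)$ be the von Neumann dimension of the range of $1_{(0,\lambda^2]}(\delta d)$ on $k$-forms. This is the trace of the kernel of that projection on the diagonal. Put
$$\alpha_k=\liminf_{\lambda\to0}\frac{\log F_k(\lambda)}{\log\lambda}.$$
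If $F_k(\lambda)\asymp\lambda^{\alpha_k}$, the heat trace on coclosed $k$-forms is $\asymp t^{-\alpha_k/2}$ for large $t$. If $G$ has a lattice, the $\alpha_k$ are the Novikov–Shubin invariants of the nilmanifold. (Lück [L] indexes them by $k+1$.)

A *weighted basis* of $\mathfrak g$ is a basis $X_i$ with positive integer weights $w_i$ such that $[X_i,X_j]$ involves only those $X_l$ with $w_l\ge w_i+w_j$. Keeping the terms with equality defines a graded Lie algebra $\mathfrak g_\infty$. Let $Q=\sum w_i$, and let $a_k$ and $b_k$ be the least and greatest weights in $H^k(\mathfrak g_\infty)$.

Every $\mathfrak g$ has a weighted basis adapted to its lower central series. For that basis, $Q$ is the exponent of volume growth, and we write $\beta_k=Q/\alpha_k$.

**Previous work.** Varopoulos proved $\beta_0=1$. Rumin [R1, R2] proved that if $\mathfrak g=\mathfrak g_\infty$ and $a_k=b_k$, then
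$$\max(1,a_{k+1}-a_k)\le Q/\alpha_k\le b_{k+1}-a_k .$$
In particular $1\le\beta_1\le r$ for Carnot groups of step $r$. Under the same hypotheses, [R2] gives representation-theoretic criteria that can narrow the interval. They are separate from the results below, and the endpoints they give are again integers. Höpfner [H] studied low-dimensional groups. Pansu and Rumin [PR] used gaps between mixed weights for the $\ell^{q,p}$ cohomology of Carnot groups.

Lott and Lück conjectured that finite Novikov–Shubin invariants are rational ([LL], [L, Conjecture 12.12]). This holds for virtually abelian and for free groups. Grabowski [G] disproved it with an element of the group ring of the lamplighter group. I know of no earlier irrational example for a closed aspherical manifold, or with a nilpotent fundamental group.

**Theorem A.** *For every simply connected nilpotent Lie group, every weighted basis and every $0\le k<n$, we have $b_{k+1}>a_k$ and, as $\lambda\to0$,*
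$$\lambda^{Q/\max(1,\,a_{k+1}-b_k)}\ \lesssim\ F_k(\lambda)\ \lesssim\ \lambda^{Q/(b_{k+1}-a_k)}.$$

This contains Rumin's algebraic pinching theorem. Its main new feature is that $G$ need not have any dilations. For a Carnot algebra of step $r$, $H^1$ has weight $1$ and $H^2$ has weights at most $r+1$ [R2, §2.4]. Hence every nilpotent Lie group of step $r$ satisfies $1\le\beta_1\le r$, and $\alpha_k\le\alpha_0$ for all $k$.

**Theorem B.**

1. *The set of values of $\beta_1$ on two-step nilpotent Lie groups is exactly the real interval $[1,2]$.*
2. *There is a closed two-step nilmanifold of dimension $61$ with $F_1(\lambda)\asymp\lambda^{\alpha_1}$ and*
$$\alpha_1=38+\frac{3400}{198+\sqrt2}\notin\mathbb Q .$$
3. *There are infinitely many rational two-step Carnot groups with distinct $\alpha_1$ whose cohomologies have the same dimension in each degree and weight.*

Thus the rationality conjecture fails for nilmanifolds, and no formula in the cohomological weights can replace the pinching.

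## 2. Proof of Theorem A

### 2.1. An approximate retraction

Let $\mathcal U_j$ be the span, in the enveloping algebra $\mathcal U$, of the products of the $X_i$ of total weight at least $j$. It is spanned by the ordered products of weight at least $j$.

A left-invariant differential operator $A$ on forms is a matrix $(A_{JI})$ over $\mathcal U$ in the coframe $\theta^I$, whose weights we denote by $w(I)$. Say that $A$ has *level* $\ge l$ if $A_{JI}\in\mathcal U_{w(J)-w(I)+l}$ for all $I,J$. Let $\operatorname{ord}A$ be the supremum of the $j$ such that all entries lie in $\mathcal U_j$. Both level and order are superadditive under composition.

Write $d=d_0+d'+d_+$, where:

- $d_0$ is the Chevalley–Eilenberg differential of $\mathfrak g_\infty$;
- $d_{\mathfrak g}=d_0+d'$ is that of $\mathfrak g$, so $d'$ lowers weight and has level $\ge1$;
- $d_+=\sum\theta^i\wedge X_i$ raises weight and has level $\ge0$.

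Let $d_0^{-1}$ be the orthogonal partial inverse of $d_0$. Let $\pi$ be the projection onto the $d_0$-harmonic forms, which represent $H^*(\mathfrak g_\infty)$. Following Rumin [R1], consider
$$\mathsf r=1-dd_0^{-1}-d_0^{-1}d=\pi+\nu_++\nu'.$$
Here $\nu_+$ raises weight and has level $\ge0$, and $\nu'$ has level $\ge1$. Since $\nu_+^{Q+1}=0$, a high power of $\nu_++\nu'$ has level $\ge2Q$. So a high power $\Pi$ of $\mathsf r$ is a finite sum
$$\Pi=\sum A_i\pi B_i+C,\qquad A_i,B_i\text{ of level}\ge0,\quad C\text{ of level}\ge2Q. \tag{1}$$
The operator $\Pi$ commutes with $d$, and $1-\Pi^2=dS+Sd$ for an invariant differential operator $S$.

### 2.2. The upper bound

For $R\ge1$, let $g_R$ be the metric making the fields $R^{w_i}X_i$ orthonormal. The structure constants in this frame are bounded in $R$. So these metrics have uniformly bounded geometry and satisfy uniform elliptic estimates.

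Let $W_R^j$ be the Sobolev spaces of $g_R$, taken with respect to one fixed Haar measure. Call a family $K_R$ *smoothing* if, for every $j$, it is bounded $W_R^{-j}\to W_R^j$ uniformly in $R$.

The family $P_R=1_{[0,1]}(\Delta_R)$ is smoothing. Its kernel is uniformly bounded relative to $\mathrm{vol}_{g_R}=R^{-Q}\mathrm{vol}_{g_1}$, so
$$\dim\operatorname{ran}P_R\lesssim R^{-Q}.$$
The operator $h_R=\delta_R\Delta_R^{-1}(1-P_R)$ is uniformly bounded on each $W_R^j$, and $1-P_R=dh_R+h_Rd$. The norms of $W_R^j$ and $W_{2R}^j$ are uniformly equivalent. Hence $K_R=h_{2R}P_R-P_{2R}h_R$ is smoothing, and $dK_R+K_Rd=P_R-P_{2R}$. For $R$ a power of two we obtain
$$1-P_R=dH_R+H_Rd,\qquad H_R=h_1+K_1+K_2+K_4+\dots+K_{R/2}.$$

The $(J,I)$ entry of a smoothing family has $L^2$ operator norm $O(R^{w(I)-w(J)})$. This remains true after multiplying the entry on both sides by fixed elements of $\mathcal U$. Also, if $A$ has level $\ge l$, then $R^lA$ has bounded coefficients in the $g_R$-orthonormal frame.

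Put $\ell=\max(b_{k+1}-a_k,\frac12)$, and expand $\Pi K_R\Pi$ on $(k+1)$-forms by (1). For the metric $g_1$, the terms with a factor $\pi$ on both sides have norm $O(R^{b_{k+1}-a_k})$. The terms containing $C$ have norm $O(R^{-Q})$. Thus $\|\Pi K_R\Pi\|\lesssim R^\ell$.

Let $\xi$ lie in the range of $1_{(0,\lambda^2]}(\delta d)$, with $\lambda\le1$. Every Sobolev norm of $d\xi$ is $O(\lambda\|\xi\|)$. Moreover
$$\xi=\Pi P_R\Pi\xi+d(S+\Pi H_R\Pi)\xi+(S+\Pi H_R\Pi)d\xi .$$
If $P_R\Pi\xi=0$, pairing with the coclosed form $\xi$ gives $\|\xi\|^2\lesssim R^\ell\lambda\|\xi\|^2$.

So when $R^\ell\lambda$ is below a fixed constant, the bounded equivariant map $P_R\Pi$ is injective on this spectral subspace. Then $F_k(\lambda)\lesssim R^{-Q}$. This proves $F_k(\lambda)\lesssim\lambda^{Q/\ell}$.

### 2.3. The lower bound

Put $\mathsf r'=1-dd_{\mathfrak g}^{-1}-d_{\mathfrak g}^{-1}d$ and $\Theta=\mathsf r'\Pi^2$. Modulo $\mathcal U_1$ we have $d\mathsf r'=d_{\mathfrak g}-d_{\mathfrak g}d_{\mathfrak g}^{-1}d_{\mathfrak g}=0$. By (1), $\operatorname{ord}(\Pi d\Pi)\ge a_{k+1}-b_k$ on $k$-forms. So the orders $j_m=\operatorname{ord}(d\Theta^m)$ on $k$-forms are nondecreasing and at least $\max(1,a_{k+1}-b_k)$.

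They are also bounded. By Dixmier [D], there is a closed invariant $(k+1)$-form $\zeta$ with nonzero class in $H^{k+1}(\mathfrak g)$. The invariant form $\Theta^m\zeta$ has the same class, so it is nonzero. Write $\zeta=d\zeta'$, where $\zeta'$ has polynomial coefficients in exponential coordinates. Each $X_i$ lowers the weighted degree of polynomials by at least $w_i$. Since $d\Theta^m\zeta'\ne0$, the order $j_m$ is at most the largest weighted degree of these coefficients.

Fix a high power $\Psi$ of $\Theta$ such that $\operatorname{ord}(d\Psi)=\operatorname{ord}(d\Psi^2)=:j$ on $k$-forms. Choose an entry $(J,I)$ of $d\Psi^2$ of order exactly $j$. By Poincaré–Birkhoff–Witt, its part of weight $j$ defines a nonzero differential operator $A_\infty$ on the group of $\mathfrak g_\infty$. Choose $f,f'\in C_c^\infty(\mathbb R^n)$ with $\langle A_\infty f,f'\rangle\ne0$.

Put $f_R(x)=f(R^{-w_1}x_1,\dots,R^{-w_n}x_n)$, define $f'_R$ in the same way, and set
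$$\xi=\Psi(f_R\theta^I),\qquad \psi=\Psi^*(f'_R\theta^J).$$
In the rescaled coordinates, the fields $R^{w_i}X_i$ converge to the invariant fields of $\mathfrak g_\infty$. Also $\delta\Psi^*=(d\Psi)^*$. Hence, for large $R$,
$$|\langle d\xi,\psi\rangle|\asymp R^{Q-j},\qquad |d\xi|+|\delta\psi|\lesssim R^{-j},\qquad|\psi|\lesssim1,$$
and these forms are supported in a set of volume $O(R^Q)$.

The projection $1_{(0,\lambda^2]}(d\delta)$ on $(k+1)$-forms has trace $F_k(\lambda)$. Being positive and invariant, its kernel is bounded everywhere by $F_k(\lambda)$. Splitting the pairing with this projection gives
$$R^{Q-j}\lesssim F_k(\lambda)\|d\xi\|_{L^1}\|\psi\|_{L^1}+\lambda^{-1}\|d\xi\|\,\|\delta\psi\|\lesssim F_k(\lambda)R^{2Q-j}+\lambda^{-1}R^{Q-2j}.$$
Taking $\lambda$ to be a large constant times $R^{-j}$ gives $F_k(\lambda)\gtrsim\lambda^{Q/j}$, which implies the lower bound. Comparison with §2.2 forces $\ell\ge1$, so $\ell=b_{k+1}-a_k$. ∎

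## 3. A family of two-step groups

Fix $q\ge1$ and a real symmetric $q\times q$ matrix $\mathcal E$ with eigenvalues $\epsilon=\epsilon_1\le\dots\le\epsilon_q$ in $(0,\frac16)$. Put $P=\frac32-3\mathcal E$.

Let $D_0$ have basis $X_1,Y_1,X_2,Y_2$, and put $B=X_2-iY_2$. Let $E$ be a real vector space of dimension $4q$, with basis the real and imaginary parts of vectors $U_j,V_j\in E\otimes\mathbb C$, $1\le j\le q$.

Let $\mathfrak g_{\mathcal E}=D\oplus\mathfrak z$ be the quotient of the free two-step Lie algebra on $D=D_0\oplus E$ by two sets of relations. The first set says that $D_0$ generates a Heisenberg algebra: $[X_1,Y_1]=[X_2,Y_2]=:Z$, and the other brackets of basis vectors of $D_0$ vanish. The second set consists of the real and imaginary parts of
$$[B,V_j]=0,\qquad -i[Y_1,U_j]+[\bar B,V_j]=0,\qquad [X_1-iY_1,V_j]=\tfrac12\sum_l(P+1)_{jl}[B,U_l]. \tag{2}$$

These $6q$ real relations have linearly independent components in $\langle X_2,Y_2\rangle\otimes E$. Therefore
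$$\mathfrak z=\mathbb RZ\oplus[D_0,E]\oplus\Lambda^2E,\qquad\dim[D_0,E]=10q,\qquad\dim[Y_1,E]=4q.$$
The growth exponent is $Q_q=16q^2+20q+6$.

**Theorem C.** *Suppose that $\gamma:=(7q+3)\epsilon/(2-\epsilon)\le\frac1{20}$. Then the group of $\mathfrak g_{\mathcal E}$ satisfies $F_1(\lambda)\asymp\lambda^{Q_q/2+\gamma}$.*

The mechanism is as follows. In a generic representation, (2) yields an ordinary differential equation with a regular singular point. Its solutions behave like $|x|^p$, and they narrowly fail to have the two $L^2$ derivatives required by the cubic relations. The cost of smoothing them depends on $p$.

The proof occupies the rest of this section and §§4–5. A simultaneous real change of basis in the $U_j$ and the $V_j$ makes $P$ diagonal, with entries $p_j=\frac32-3\epsilon_j\in(1,\frac32)$. The order of magnitude of $F_1$ does not depend on the metric. We take the real basis of $D$ orthonormal, $D\perp\mathfrak z$, and $|Z|=1$.

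Constants depend only on these data, and $\lambda$ is small. We write $O(t)$ for a vector of norm $\lesssim t$. Set $s_0=\lambda^{1/(2-\epsilon)}$, so that
$$\lambda^{Q_q/2+\gamma}=s_0^{14q+6}\lambda^{8q^2+3q}. \tag{3}$$

### 3.1. Representations

Write $\omega\in\mathfrak z^*$ as $(z,\kappa,\sigma)$ according to the splitting above. Put $\kappa_1(e)=\omega([Y_1,e])$ for $e\in E$.

For almost every $\omega$, the form $\omega([\cdot,\cdot])$ on $D$ is nondegenerate; see (5). There is then one irreducible unitary representation in which each $W\in\mathfrak z$ acts by $i\omega(W)$. We use the same letter for an element of $\mathfrak g_{\mathcal E}$ and its operator. On 1-forms with values in the smooth vectors,
$$dc(\xi,\xi')=\xi c(\xi')-\xi'c(\xi)-c([\xi,\xi']).$$

The Laplacian has discrete spectrum and smooth eigenforms. Let $\mathcal L_\omega$ be the span of the coclosed eigenforms of degree one with eigenvalue at most $\lambda^2$, and let $N_\omega(\lambda)$ be its dimension.

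Cartan's formula reads $i\omega(W)=d\iota_W+\iota_Wd$. It shows that closed forms are exact. Pairing it with a coclosed form shows that $\mathcal L_\omega=0$ unless $|\omega|\le\lambda$. The Plancherel formula [MW] gives
$$F_1(\lambda)=\mathrm{const}\int_{|\omega|\le\lambda}N_\omega(\lambda)\,|\mathrm{Pf}\,\omega|\,d\omega. \tag{4}$$
By complex conjugation, we may restrict to $z=s^2$ with $s>0$.

For $e\in E$, let $\tilde e\in e+D_0$ be the vector that is $\omega$-orthogonal to $D_0$. Put $\sigma'(e,e')=\omega([\tilde e,\tilde e'])$. Then $\sigma'-\sigma$ depends only on $(s,\kappa)$, and
$$|\sigma'-\sigma|\lesssim|\kappa|^2/s^2,\qquad|\mathrm{Pf}\,\omega|=s^4|\mathrm{Pf}\,\sigma'|. \tag{5}$$

The representation space is $L^2(\mathbb R^2_{x,y})\otimes M$, where the $\tilde e$ act irreducibly on $M$, and
$$X_1=s\partial_x,\quad Y_1=isx,\quad X_2=s\partial_y,\quad Y_2=isy,\quad e=\tilde e+s^{-1}\bigl(-\kappa_1(e)\partial_x+\ell_e\bigr). \tag{6}$$
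Here $\ell_e$ is a combination of $x,y,\partial_y$ with coefficients $O(|\kappa|)$.

With $a=\partial_y+y$, we have $B=sa$ and $\bar B=-sa^*$. Let $h_0=e^{-y^2/2}$ and $h_1=a^*h_0$, so that $ah_0=0$ and $ah_1=2h_0$.

We use standard facts about the oscillator $H=-\sum_{i=1}^{2l}T_i^2$ of an irreducible Weyl system with nondegenerate commutator form $\varsigma$. Its eigenvalues are $\sum\nu_j(2n_j+1)$, where $\pm i\nu_j$ are the eigenvalues of $\varsigma$. Hence its least eigenvalue is $\asymp|\varsigma|$, and
$$\operatorname{rank}1_{[0,t]}(H)\le t^l/|\mathrm{Pf}\,\varsigma|,\qquad\|T_iT_jf\|\lesssim\|Hf\|. \tag{7}$$
The second estimate is uniform in $\varsigma$ and holds without irreducibility.

### 3.2. A crude bound

Let $|\omega|\le\lambda$, and let $c$ be any smooth 1-form with $\|c\|=1$ and $\|dc\|\le\lambda$. For unit vectors $\xi,\xi'\in D$ and $W\in\mathfrak z$,
$$\xi c(W)=O(\lambda),\qquad c(W)=O(\lambda^{1/2}),\qquad\xi c(\xi')-\xi'c(\xi)=O(\lambda^{1/2}). \tag{8}$$
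The first estimate follows from the formula for $dc(\xi,W)$. For the second, pair the formula for $dc(\xi,\xi')$ with $c([\xi,\xi'])$, integrate by parts, and use the first. The third then follows.

If $\xi_i$ is the basis of $D$, integration by parts gives
$$\sum_{i,j}\|\xi_ic_j\|^2=\sum_{i<j}\|\xi_ic_j-\xi_jc_i\|^2+\Big\|\sum_i\xi_ic_i\Big\|^2+O(|\omega|)\sum_i\|c_i\|^2. \tag{9}$$
The same holds for the basis of $D_0$, with $O(s^2)$ in place of $O(|\omega|)$.

For $c\in\mathcal L_\omega$, apply (9) to $c_i=c(\xi_i)$. By (8) and $\delta c=0$, the left side is $O(\lambda\|c\|^2)$. Min–max and (7) give
$$N_\omega(\lambda)|\mathrm{Pf}\,\omega|\lesssim\lambda^{\dim D/2}.$$
Consequently, *the region $|z|\le\lambda^{1+1/20}$ contributes $O(\lambda^{Q_q/2+1/20})$ to (4).*

## 4. The lower bound in Theorem C

Consider the $\omega$ with
$$s_0\le s\le2s_0,\quad|\kappa_1|\le s^2,\quad|\kappa|\le s\lambda^{1/2},\quad|\sigma|\le\lambda,\quad\sigma(\operatorname{Re}U_1,\operatorname{Im}U_1)\le0.$$
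For these, $|\omega|+|\sigma'|\lesssim\lambda$. By scaling and compactness, the integral of $|\mathrm{Pf}\,\sigma'|$ over the half-ball in $\sigma$ is $\gtrsim\lambda^{2q+2q(4q-1)}=\lambda^{8q^2}$. So this set has Plancherel measure
$$\gtrsim s_0^{6}\,s_0^{8q}\,(s_0\lambda^{1/2})^{6q}\,\lambda^{8q^2},$$
which equals (3). It suffices to prove $N_\omega(C\lambda)\ge1$ almost everywhere on it, for a fixed $C$.

Put $p=p_1$ and $\rho=s^{1/3}$. Fix a smooth function $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
$$v=\chi(x/\rho)\,x^{p+1}e^{-x^2/2},\qquad w=(v'+xv)/(p+1).$$
Then $\|w\|\asymp1$, and direct differentiation gives
$$s\|xw-v\|\lesssim s\rho^{p+3/2}\asymp\lambda,\qquad s^2\|w''\|\lesssim s^2\rho^{p-3/2}\asymp\lambda.$$
Apart from $w''$, every product of at most two of $x,\partial_x$ applied to $v$ or $w$ has bounded norm.

Let $g\in M$ be a unit ground state of $\tilde H=-\sum\tilde e^2$, the sum being over the basis of $E$. Its eigenvalue is $O(\lambda)$. Define
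$$c(V_1)=vh_0g,\qquad c(U_1)=wh_1g.$$
Let $c$ vanish on $D_0$, on the other $U_j,V_j$, and on all $\bar U_j,\bar V_j$. By (6) and (7), first $D$-derivatives of these components are $O(\lambda^{1/2})$, and second $D$-derivatives are $O(\lambda)$.

Fix a complement to the space of relations in $\Lambda^2D$. Define $c$ on $\mathfrak z$ so that $dc$ vanishes on this complement. Then $c(W)$ is a combination of first derivatives of $c|_D$, so $dc=O(\lambda)$ on $\mathfrak g_{\mathcal E}\wedge\mathfrak z$. On the defining relations, the only nonzero value of $dc$ is $s(xw-v)h_1g$. Thus $\|dc\|\lesssim\lambda$.

Finally, the sign condition on $\sigma$ gives $\|U_1f\|\le\|\bar U_1f\|$ for every smooth vector $f$. Since $c(\bar U_1)=0$,
$$1\lesssim\|c(U_1)\|\le\|c(U_1)-U_1f\|+\|\bar U_1f\|\lesssim\|c-df\|.$$
So the coclosed part of $c$ has norm $\gtrsim1$, and min–max gives $N_\omega(C\lambda)\ge1$. ∎

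## 5. The upper bound in Theorem C

### 5.1. A lemma on the differential equation

**Lemma.** *Fix $1<p<\frac32$, and put $\varphi=x^pe^{-x^2/2}$ for $x>0$. Let $v,w$ be Schwartz functions with values in a Hilbert space, and put*
$$f_1=xw-v,\qquad f_2=v'+xv-(p+1)w,\qquad g=e^{1/2}v(1).$$
*For small $\rho>0$ the following hold.*

*(a) If $\|f_i\|_{L^2}\le\tau$ for $i=1,2$, then $v-x\varphi g$ and $w-\varphi g$ have norm $O(\tau/\rho)$ in $L^2(\rho,\infty)$.*

*(b) Suppose that on $(0,1)$ each $f_i$ is the sum of a function of $L^2$ norm at most $\tau$ and a function of supremum norm at most $\tau\rho^{-1/2}$. Then*
$$\|g\|\lesssim\rho^{3/2-p}\bigl(\|w''\|_{L^2(\rho,2\rho)}+\rho^{-3}\tau\bigr).$$

*Proof.* Variation of constants gives
$$\mathsf y(x):=v-x\varphi g=x\varphi(x)\int_1^x\frac{tf_2(t)+(p+1)f_1(t)}{t^2\varphi(t)}\,dt,\qquad w-\varphi g=\frac{\mathsf y+f_1}{x}.$$

(a) For $x\ge t\ge1$ we have $x\varphi(x)/(t\varphi(t))\lesssim e^{-(x-t)}$. So $\|\mathsf y\|_{L^2(1,\infty)}\lesssim\tau$ by Young's inequality. For $x\le1$, Cauchy–Schwarz gives $\|\mathsf y(x)\|\lesssim\tau x^{-1/2}$. These two bounds prove (a).

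(b) The same formula gives $\|\mathsf y(x)\|\lesssim\tau\rho^{-1/2}$ on $(\rho,2\rho)$. Hence $\|w-\varphi g\|_{L^2(\rho,2\rho)}\lesssim\tau/\rho$. Take a nonzero $\psi\ge0$ in $C_c^\infty(1,2)$. Two integrations by parts give
$$\int w''\psi(x/\rho)\,dx=g\int\varphi''\psi(x/\rho)\,dx+O(\tau\rho^{-5/2}).$$
The coefficient of $g$ is $\asymp\rho^{p-1}$, because $p(p-1)>0$. The left side is $O(\rho^{1/2}\|w''\|_{L^2(\rho,2\rho)})$. ∎

### 5.2. Estimates for small eigenforms

By §3.2 and $\gamma\le\frac1{20}$, we may assume that $|\omega|\le\lambda$ and
$$1\le T:=\lambda/s^2\le\lambda^{-1/20}.$$
Then
$$T^{4/3}\lambda^{1/12}\le\lambda^{1/60}. \tag{10}$$

Below, $X$ runs over the basis of $D_0$, and $e,e'$ run over the real basis of $E$. The symbol $o(1)$ refers to $\lambda\to0$, uniformly in everything else. Let $\|f\|_j$ be the sum of the norms of all products of at most $j$ of $x,y,\partial_x,\partial_y$ applied to $f$.

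Take $0\ne c_0\in\mathcal L_\omega$. The oscillator $L=-\sum X^2$ is invertible on smooth vectors. So there is a unique $c=c_0-df$, depending linearly on $c_0$, such that
$$\sum_XXc(X)=0. \tag{11}$$
We have $\|c\|\ge\|c_0\|$, and we normalize $\|c\|=1$. Then $\|dc\|\le\lambda$, so (8) holds. First derivatives of $dc$ are also $O(\lambda)$, by Gårding's inequality, since $dc$ is a sum of eigenforms with eigenvalues at most $1$.

Put $\eta=c|_{D_0}$ and $u=c|_E$.

**Step 1: a priori bounds.** We claim that
$$\|\eta\|_1\lesssim\lambda/s,\qquad\|u\|_2\lesssim T,\qquad\|e'e\eta\|+\|Xeu\|\lesssim\lambda. \tag{12}$$

Given $X$, evaluate $ddc=0$ on $X$ and the pair $(X_i,Y_i)$ that does not contain $X$. This expresses
$$dc(X,Z)=Xc(Z)-is^2\eta(X)$$
as a sum of first $D_0$-derivatives of vectors of size $O(\lambda)$. Apply $X$ and sum. By (11), $Lc(Z)$ is a sum of second $D_0$-derivatives of such vectors. So $c(Z)=O(\lambda)$, by the adjoint of the second estimate in (7).

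The same identity now expresses $s^2\eta$ as a sum of first derivatives of vectors of size $O(\lambda)$. Hence $s^2\|\eta\|^2\lesssim\lambda\sum\|X\eta\|$. Formula (9) for $D_0$ gives $\sum\|X\eta\|^2\lesssim\lambda^2+s^2\|\eta\|^2$. Together these prove the first bound.

Next use the identity
$$Xu(e)=e\eta(X)+c([X,e])+dc(X,e). \tag{13}$$
First $D$-derivatives of the last two terms are $O(\lambda)$. Apply $X$, sum, and use (11) and $|\omega|\le\lambda$. This gives $Lu=O(\lambda)$, which is the second bound.

Applying $e'$ to (13) instead gives
$$e'e\eta(X)=Xe'u(e)+O(\lambda).$$
Pair this with $e'e\eta(X)$, sum over $X$, and integrate by parts twice. By (11),
$$\sum_XXe'e\eta(X)=\sum_X\bigl([X,e']e+[X,e]e'\bigr)\eta(X),$$
and the brackets are scalars of size $O(\lambda)$. So $S=\max_{e,e'}\|e'e\eta\|$ satisfies $S^2\lesssim\lambda S$. This completes the proof of (12).

By (8), (12) and interpolation,
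$$\|u\|=1+o(1),\qquad\|u\|_1\lesssim T^{1/2},\qquad\|e\eta\|\lesssim\lambda s^{-1/2}.$$

**Step 2: the shape of $u$.** Evaluate $dc$ on the relations (2) and their conjugates. Each of the vectors
$$au(V_j),\qquad xu(U_j)-a^*u(V_j),\qquad(\partial_x+x)u(V_j)-\tfrac{p_j+1}2\,au(U_j),$$
$$a^*u(\bar V_j),\qquad xu(\bar U_j)-au(\bar V_j)$$
has the form
$$s^{-1}\Big(\sum\mathrm{const}\cdot e\eta(X)+O(\lambda)\Big). \tag{14}$$
Its norm is therefore $\lesssim\lambda s^{-3/2}\le\tau_0:=T\lambda^{1/4}$.

Expand in Hermite functions of $y$. Let $v_j$ be the $h_0$-coefficient of $u(V_j)$, and let $w_j$ be the $h_1$-coefficient of $u(U_j)$. They are $M$-valued functions of $x$.

Recall that $\|a^*f\|^2=\|af\|^2+2\|f\|^2$, and that $\|af\|^2\ge2\|f\|^2$ if $f$ has no $h_0$-component. Thus $u(\bar V_j)$ and $u(V_j)-v_jh_0$ are $O(\tau_0)$, as are their images under $a$ and $a^*$. It follows that $xu(\bar U_j)$ and $x(u(U_j)-w_jh_1)$ are $O(\tau_0)$. The inequality $\|f\|^2\le2\|xf\|\|\partial_xf\|$ then shows that $u(\bar U_j)$ and $u(U_j)-w_jh_1$ are $o(1)$.

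For the pair $(v_j,w_j)$, the functions $f_1,f_2$ of the Lemma are Hermite coefficients of the second and third vectors listed above. Put
$$\varphi_j^\pm=1_{\{\pm x>0\}}|x|^{p_j}e^{-x^2/2},\qquad g_j^\pm=\pm e^{1/2}v_j(\pm1).$$
Apply part (a) with $\rho=\tau_0^{2/3}$ on both half-lines, using the symmetry $(x,v,w)\mapsto(-x,-v,w)$. On $|x|\le\rho$, use that $v_j$, $w_j$ and $g_j^\pm$ are $O(T)$ pointwise, by Sobolev embedding. The total error is $O(T\tau_0^{1/3})$, which is $o(1)$ by (10).

Hence $u=\Phi+o(1)$, where
$$\Phi(U_j)=\sum_\pm\varphi_j^\pm h_1g_j^\pm,\qquad\Phi(V_j)=\sum_\pm x\varphi_j^\pm h_0g_j^\pm,\qquad\Phi(\bar U_j)=\Phi(\bar V_j)=0.$$
In particular, $g=(g_j^\pm)\in M^{2q}$ has norm $\asymp1$, and $\|X\Phi\|\lesssim s$.

**Step 3: bounds on $\kappa$ and on the multiplicity.** Let $\zeta,\zeta'$ run over the $U_j$ and $V_j$, and put $\Lambda=\lambda-\sum\zeta\bar\zeta$. Then $\Lambda\ge\lambda$, and $\Lambda$ differs from $-\sum e^2$ by a scalar $O(\lambda)$. So $\Lambda^{-1}ee'$, $e\Lambda^{-1}e'$ and $\lambda^{1/2}e\Lambda^{-1}$ are uniformly bounded.

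By (8), $\bar\zeta u(\zeta')=\zeta'u(\bar\zeta)+O(\lambda^{1/2})$. Therefore
$$u(\zeta')=\Lambda^{-1}\Big(\lambda u(\zeta')+\sum_\zeta\zeta\,O(\lambda^{1/2})\Big)-\sum_\zeta\Lambda^{-1}\zeta\zeta'u(\bar\zeta).$$
The last sum is $o(1)$ by Step 2. Call the first term $u^\flat(\zeta')$, and set $u^\flat(\bar\zeta')=0$. Then
$$u^\flat=\Phi+o(1),\qquad\|eu^\flat\|\lesssim\lambda^{1/2}.$$

Consequently there is a constant $t_0>0$ such that, for $|t|,|t'|\le t_0$, the unitaries $\exp(tX/s)$ and $\exp(t'e/\lambda^{1/2})$ move $u^\flat$ by at most $\frac1{10}$. Their commutator is the scalar
$$\exp\bigl(itt'\omega([X,e])/(s\lambda^{1/2})\bigr).$$
It moves $u^\flat$ by at most $\frac25$. Since $\|u^\flat\|=1+o(1)$, it is never $-1$. Thus
$$|\kappa|\lesssim s\lambda^{1/2}. \tag{15}$$

Choose fixed Schwartz functions of $(x,y)$ biorthogonal to the two functions $\varphi_j^\pm h_1$. Pairing $u^\flat(U_j)$ with them gives a vector $g^\flat=g+o(1)$ in $M^{2q}$. Use (6), and move $e-\tilde e$ onto the Schwartz functions. This gives
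$$\|\tilde eg^\flat\|\lesssim\lambda^{1/2}+|\kappa|/s\lesssim\lambda^{1/2}.$$
So for a large fixed $K$, the projection $\mathsf P=1_{[0,K\lambda]}(\tilde H)$ on $M$ satisfies
$$\|\mathsf Pg\|\gtrsim1. \tag{16}$$

Since $c_0$ was arbitrary, the linear map $c_0\mapsto\mathsf Pg$ is injective on $\mathcal L_\omega$. By (5) and (7),
$$N_\omega(\lambda)|\mathrm{Pf}\,\omega|\lesssim s^4\lambda^{2q}. \tag{17}$$

**Step 4: the sharp constraint.** Put
$$\mu=\max(s^2,|\kappa_1|),\qquad\rho^3=\mu^2/s^3,\qquad\tau=\lambda\mu/s^3.$$
Then $\tau\ge\lambda/s$ and $\rho^{-3}\tau=\lambda/\mu$. Also $\rho^3\lesssim T^2\lambda^{1/2}$, so $T\rho^{1/2}=o(1)$ by (10). We apply part (b) of the Lemma to $(\mathsf Pv_j,\mathsf Pw_j)$ on both half-lines.

To check its hypothesis, insert (6) into (14), apply $\mathsf P$, and take Hermite coefficients. By (12):

- The term $s^{-2}\kappa_1(e)\partial_x\mathsf P\eta$ and the term $O(\lambda/s)$ have $L^2$ norm $O(\tau)$.
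- The coefficients of $s^{-1}\mathsf P\tilde e\eta$ and $s^{-2}\ell_e\mathsf P\eta$ are $O(T\lambda/s)=O(\tau\rho^{-1/2})$ pointwise on $[-1,1]$. This uses Sobolev embedding, $\|\mathsf P\tilde e\|\lesssim\lambda^{1/2}$ and $|\kappa|\lesssim\lambda$.

It remains to bound the second derivative. By (12) and (6), $s^2\|w_j''\|\lesssim\lambda$ and
$$\kappa_1(e)\partial_x^2\mathsf Pu=s\mathsf P\tilde e\,\partial_xu+\partial_x\ell_e\mathsf Pu-\mathsf PX_1eu.$$
The first term on the right is $O(s\lambda^{1/2}T^{1/2})=O(\lambda)$. The third is $O(\lambda)$ by (12). The $h_1$-coefficient of the second is $O(\lambda T)$ pointwise on $[-1,1]$. So its $L^2$ norm on $\rho\le|x|\le2\rho$ is $O(\lambda T\rho^{1/2})=O(\lambda)$. Altogether,
$$\|\mathsf Pw_j''\|_{L^2(\rho\le|x|\le2\rho)}\lesssim\lambda/\mu.$$

Since $\frac32-p_j\ge3\epsilon$, the Lemma and (16) give $1\lesssim\rho^{3\epsilon}\lambda/\mu$. Equivalently,
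$$\mu^{1-2\epsilon}s^{3\epsilon}\lesssim\lambda=(s_0^2)^{1-2\epsilon}s_0^{3\epsilon}.$$
Because $\mu\ge s^2$ and $3\epsilon/(1-2\epsilon)\le1$, we conclude that
$$s\lesssim s_0,\qquad|\kappa_1|\lesssim s_0^3/s. \tag{18}$$

### 5.3. Integration

In the region under consideration, $N_\omega(\lambda)$ vanishes unless (15), (18) and $|\sigma|\lesssim\lambda$ hold. By (17), the region contributes to (4) at most a constant times
$$\int_0^{Cs_0}s^4\lambda^{2q}\,\lambda^{2q(4q-1)}\,(s_0^3/s)^{4q}\,(s\lambda^{1/2})^{6q}\,s\,ds\ \asymp\ s_0^{14q+6}\lambda^{8q^2+3q}.$$
This equals (3). Together with §3.2 and §4, it proves Theorem C. ∎

## 6. Proof of Theorem B

**Part 1.** Theorem A shows that the values lie in $[1,2]$. It also shows that $F_0\asymp\lambda^Q\lesssim F_1$ for every nilpotent group. So $F_1$ is comparable to $F_0+F_1$, the spectral density of the full Laplacian on 1-forms.

By separation of variables, $F_1^G\asymp\lambda^\alpha$ therefore implies $F_1^{G\times\mathbb R^m}\asymp\lambda^{\alpha+m}$. If $\alpha=Q/2+\gamma$, then
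$$\beta_1(G\times\mathbb R^m)=\frac{Q+m}{Q/2+\gamma+m}.$$
This equals a given $\beta\in(1,2]$ exactly when
$$\gamma=(1-1/\beta)(\vartheta Q-m),\qquad\vartheta=\frac{2-\beta}{2\beta-2}. \tag{19}$$

Suppose that $\beta$ is irrational. Then $\vartheta$ is irrational. By Weyl's equidistribution theorem for polynomials, the fractional part of $\vartheta Q_q$ lies in $(0,\frac1{20})$ for some $q$. Take $m=\lfloor\vartheta Q_q\rfloor$. The number $\gamma$ in (19) then lies in $(0,\frac1{20})$, and Theorem C realizes it with a scalar matrix $\mathcal E$.

Suppose that $\beta$ is rational. Take the free two-step group on $l\ge2$ generators, with $l$ chosen so that $m=\vartheta l^2$ is an integer. It has $Q=l^2$. Its $H^2$ has pure weight $3$, so $\gamma=0$ and (19) holds.

Finally, the five-dimensional Heisenberg group has $\beta_1=1$ [R2, §4.1].

**Part 2.** Take $q=2$ and
$$\mathcal E=\frac1{100}\begin{pmatrix}1&1\\1&3\end{pmatrix},$$
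whose eigenvalues are $(2\pm\sqrt2)/100$. The relations (2) are rational, so the group has a cocompact lattice by Malcev's criterion. Its dimension is $12+49=61$, and $Q_2=110$.

The condition $\gamma\le\frac1{20}$ reads $\epsilon\le2/341$. It holds because $\sqrt2>482/341$. Theorem C gives
$$\alpha_1=55+\frac{17\epsilon}{2-\epsilon}=38+\frac{34}{2-\epsilon}=38+\frac{3400}{198+\sqrt2}.$$

**Part 3.** Take $q=1$ and rational $\epsilon\in(0,2/201]$. In a fixed graded basis, the structure constants are rational functions of $\epsilon$. So the dimensions of the cohomology in each degree and weight are constant outside a finite set of $\epsilon$. On the other hand, $\alpha_1=21+10\epsilon/(2-\epsilon)$ is strictly increasing in $\epsilon$. ∎
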